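# The Hausdorff dimension of Talbot fractals and of Riemann's non-differentiable function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that periodic Schrödinger and Benjamin–Ono waves, linear or nonlinear, with discontinuous data of bounded variation have graphs of Hausdorff dimension 3/2 at almost every time. We also prove that the graph of Riemann's function has Hausdorff dimension 5/4, and we obtain Berry's values 7/4 and 5/4 on rational space-time lines.

## 1. Introduction

A periodic dispersive wave with a jump in its initial datum revives at rational times and is fractal at typical times. For the Schrödinger equation, Berry [Be] predicted graphs of dimension 3/2 in space, 7/4 in time, and 5/4 along special diagonals. Boulton, Olver, Pelloni and Smith [BOPS] described the cusped revivals of the linearised Benjamin–Ono (BO), intermediate long wave (ILW) and Smith equations. They pointed to the apparently fractal profiles at irrational times, and asked whether the revivals persist for the nonlinear equations.

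**Previous results.** The known lower bounds concern box dimension.

- Rodnianski [Ro] obtained upper box dimension 3/2 for Schrödinger profiles at almost every time. This was extended to the cubic equation [ET] and to the density [CET, At].
- Upper box dimension 3/2 was proved for linear BO by Boulton, Macpherson and Pelloni [BMP], and for nonlinear BO by Boulton and Pelloni [BP]. See also Chen [Ch].
- Erdoğan and Shakan [ES] bounded the box dimension on space-time lines.
- Chamizo and Córdoba [CC] showed that the graph of Riemann's function has box dimension 5/4. See [WZ] for extensions.

Box dimension gives no lower bound for Hausdorff dimension. The latter is known for Weierstrass-type graphs [Sh, RS, LPTX] and has been studied for randomised Riemann-type series [LLZ]. To my knowledge it had not been determined for any of the graphs below.

**New results.** Write $e(x)=e^{2\pi ix}$. We say that a real function *has dimension $d$* if it is continuous and its graph over every nondegenerate compact interval has both Hausdorff and box dimension $d$.

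**Theorem A.** *Let $u_0\in BV(\mathbb R/2\pi\mathbb Z)$ have at least one jump. For almost every $t$, the following functions of $x$ have dimension $3/2$.*

1. *$\operatorname{Re}u$, $\operatorname{Im}u$ and $|u|^2$, where $iu_t+u_{xx}=0$ or $iu_t+u_{xx}\pm|u|^2u=0$, and $u(0)=u_0$.*
2. *For real $u_0$, the solutions $\sum\hat u_0(n)e^{i(nx-\Omega(n)t)}$ of the linearised BO, ILW and Smith equations. Here $\Omega(n)$ is $n|n|$, $n^2\coth(\delta n)-n/\delta$ or $n\sqrt{n^2+1/\delta}$, with $\delta>0$.*
3. *For real $u_0$, the solution of the nonlinear BO equation $u_t=\mathcal Hu_{xx}-(u^2)_x$.*

*If $u_0$ is piecewise Lipschitz with its jumps in $2\pi\mathbb Q$, this holds for every $t$ such that $t/2\pi$ is badly approximable.*

For a nonzero periodic sequence $\gamma:\mathbb Z\to\mathbb C$, put
$$R_\gamma(t)=\sum_{n\ge1}\frac{\gamma(n)e(n^2t)}{n^2}\quad(\gamma\text{ even}),\qquad R_\gamma(t)=\sum_{n\ge1}\frac{\gamma(n)e(n^2t)}{n}\quad(\gamma\text{ odd}).$$

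**Theorem B.** *$\operatorname{Re}R_\gamma$ has dimension $5/4$ for even $\gamma$ and $7/4$ for odd $\gamma$. In particular, the graph of Riemann's function $\sum_{n\ge1}n^{-2}\sin(n^2x)$ has Hausdorff dimension $5/4$.*

**Corollary C.** *Let $iu_t+u_{xx}=0$, where $u_0$ is a step function with jumps in $2\pi\mathbb Q$. Restrict $u$ to a line $x=x_0+2vt$ with $x_0\in2\pi\mathbb Q$ and $v\in\mathbb Q$. Unless the restriction is constant, $\operatorname{Re}u$, $\operatorname{Im}u$ and $|u|^2$ all have dimension $7/4$, or all have dimension $5/4$.*

Section 4 gives the criterion that decides between the two values. We do not treat irrational lines, cubic dispersion, or the nonlinear ILW and Smith equations.

**Method.** Blowing up the graph at a typical point gives a self-similar random function. We need its occupation measure to have dimension one. Its law has an analytic one-parameter symmetry, Galilean or modular. We show that the vector of Taylor coefficients along this symmetry has a strictly better dimension bound than the function itself. The restricted projection theorem of Gan, Guo and Wang [GGW] returns this gain to the function, and we iterate. For BO the symmetry is not differentiable, and a second iteration is needed.

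Several ideas are borrowed. The passage from blow-ups to dimension is modelled on Hochman and Shmerkin [HS], and the reduction to a measure on the line follows Ledrappier [Le]. Scaling limits of theta sums and their symmetries were studied by Cellarosi and Marklof [CM]. Martingales are used to produce invariance as in [CE], and restricted projections to gain dimension as in [LM].

## 2. From blow-ups to dimension

Fix $0<\alpha<1$. Let $\mathcal X$ be the Polish space of continuous $F:\mathbb R\to\mathbb C$ with $F(0)=0$, under locally uniform convergence. Put
$$T_yF=F(y+\cdot)-F(y),\quad S_rF=r^{-\alpha}F(r\,\cdot),\quad M_bF(s)=\int_0^se(bu)\,dF(u),\quad F_{x,r}=S_rT_xF.$$
Integrals of smooth functions against $dF$ are defined by integration by parts.

A random $F\in\mathcal X$ is *stationary* if its law is invariant under all $T_y$. It is *self-similar* if its law is invariant under $S_{1/2}$. By Poincaré recurrence, a self-similar $F$ almost surely satisfies
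$$F\equiv0\quad\text{or}\quad S_{2^{-j}}F\not\to0.\tag{1}$$

For real $f$ let
$$\ell(f,\delta)=|\{s\in[-1,1]:|f(s)|\le\delta\}|.$$
A random real $f$ has property $\mathcal P(a)$ if $\delta^{-a}\ell(f,\delta)\to0$ in probability as $\delta\to0$. This is trivial for $a<0$. We call $f$ *full* if $\mathcal P(a)$ holds for all $a<1$.

A continuous function $U$ is *tight at $x$* if the measures $\frac1n\sum_{j<n}\delta_{U_{x,2^{-j}}}$ form a tight family. A random function whose law is a limit point of this sequence is a *tangent* of $U$ at $x$. Tangents are self-similar.

**Lemma 1.** *Let $L\ge2$ be an integer and $B\ge1$. Let $E$ lie in an interval of length $L^{-n}$, and let $E_{j,k}\subset E$ for $n\le j<k\le n'$. Assume:*

- *the part of $E_{j,k}$ in any interval of length $L^{-j}$ is covered by at most $B^{k-j}$ intervals of length $L^{-k}$;*
- *for each $x\in E$, all but at most $Q$ integers $j\in[n,n')$ satisfy $x\in\bigcup_kE_{j,k}$.*

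*Then $E$ is covered by at most $(3B)^{n'-n}L^Q$ intervals of length $L^{-n'}$.*

*Proof.* Give each $x$ an itinerary from $n$ to $n'$. At $j$, jump to the least $k$ with $x\in E_{j,k}$. If there is none, step to $j+1$. Each level starts a jump, starts a step, or is skipped, so there are at most $3^{n'-n}$ itineraries. For a fixed itinerary, a jump multiplies the number of covering intervals by at most $B^{k-j}$, and each of the at most $Q$ steps multiplies it by $L$. ∎

**Proposition 2.** *Let $f$ be real and continuous. Suppose that at each point of a set $A$ of positive measure, $f$ is tight and all its tangents are full. Then the graph of $f|_A$ has Hausdorff dimension at least $2-\alpha$.*

*Proof.* Fix $0<\varepsilon<\alpha/2$ and $L=2^p$ with $L^\varepsilon\ge6$. For $l\ge1$ and $\lambda=L^{-l}$, let $O_l$ be the open set of real $g\in\mathcal X$ such that
$$\sup_{|s|\le\lambda}|g(s)|<\lambda^{\alpha-\varepsilon},\qquad |\{|s|\le2:|g(s)|\le2\lambda^{\alpha-\varepsilon}\}|<\lambda^{\alpha-2\varepsilon}.$$
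A full self-similar function lies in $O_l$ with probability tending to $1$. The set of tangent laws at $x\in A$ is compact. Hence a single finite union $O_1\cup\dots\cup O_{l_0}$ has mass greater than $1-\varepsilon/p$ for all of them, and so for all sufficiently late empirical measures.

Consequently there are $l_0$ and a set $A'\subset A$ of positive measure with the following property. For $x\in A'$ and $n\ge l_0$, all but $\varepsilon n$ of the $j<n$ satisfy $f_{x,L^{-j}}\in O_1\cup\dots\cup O_{l_0}$.

Take a square of side $L^{-n}$, and let $E$ be the set of $x\in A'$ with $(x,f(x))$ in it. Put $n'=\lfloor n/\alpha\rfloor$ and $E_{j,k}=\{x\in E:f_{x,L^{-j}}\in O_{k-j}\}$.

Write $r=L^{-j}$ and $\lambda=L^{j-k}$. On $E$, the function $f$ varies by at most $L^{-n}\le(\lambda r)^\alpha$. Take a maximal $\lambda r/2$-separated set $\{x_i\}$ in the part of $E_{j,k}$ lying in an interval of length $r$. The intervals $|y-x_i|<\lambda r/4$ are disjoint, and on them
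$$|y-x_1|\le2r,\qquad |f(y)-f(x_1)|\le2\lambda^{\alpha-\varepsilon}r^\alpha.$$
So there are at most $2\lambda^{\alpha-1-2\varepsilon}$ points $x_i$. Lemma 1 applies with $B=2L^{1-\alpha+2\varepsilon}$ and $Q=\varepsilon n'+l_0$, and gives
$$|E|\le L^{-n'+(1-\alpha)(n'-n)+4\varepsilon n'+l_0}\le CL^{-n(2-\alpha-4\varepsilon/\alpha)}.$$
Apply the mass distribution principle and let $\varepsilon\to0$. ∎

Say that a continuous $U:\mathbb R\to\mathbb C$ is *of type $\alpha$* if:

- (i) for almost every $x$, $U$ is tight at $x$, and $\operatorname{Re}(cF)$ is full for every tangent $F$ and every $c\in\mathbb C\setminus\{0\}$;
- (ii) $\sum_I\operatorname{osc}_IU=O_\varepsilon(r^{\alpha-1-\varepsilon})$ for every $\varepsilon>0$, when a fixed compact interval is divided into intervals $I$ of length $r$.

Condition (ii) is preserved by sums, products and conjugation. For a real function it bounds the upper box dimension of the graph by $2-\alpha$. It holds for functions that are Hölder of every order less than $\alpha$.

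**Lemma 3.** *Let $U$ be of type $\alpha$. Let $h$ be locally Lipschitz and nowhere zero, and let $g\in H^s_{\rm loc}$ with $s>\max(\alpha,1/2)$. If $V=hU+g$, then $\operatorname{Re}V$, $\operatorname{Im}V$ and $|V|^2$ have dimension $2-\alpha$.*

*Proof.* We may assume $s<1$. The fractional Sobolev inequality gives
$$\operatorname{osc}_Ig\le C|I|^{s-1/2}\Big(\int_I\mathcal D\Big)^{1/2},\qquad \mathcal D(x)=\int_{-1}^1\frac{|g(x+y)-g(x)|^2}{|y|^{1+2s}}\,dy\in L^1_{\rm loc}.$$
By Cauchy–Schwarz,
$$\sum_I\operatorname{osc}_Ig=O(r^{s-1})\qquad(g\in H^s_{\rm loc},\ 1/2<s<1).\tag{2}$$
This proves the upper bounds.

At Lebesgue points of $\mathcal D$ we have $g(x+y)-g(x)=O(|y|^s)$, so $V_{x,r}-h(x)U_{x,r}\to0$. Thus $V$ is of type $\alpha$, and Proposition 2 applies to its real and imaginary parts. In particular, the open set $\{V\ne0\}$ meets every interval. On this set Proposition 2 also applies to $|V|^2$, because
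$$|V(x+y)|^2-|V(x)|^2=\operatorname{Re}\big[(2\overline{V(x)}+o(1))(V(x+y)-V(x))\big].\qquad∎$$

## 3. Analytic symmetry forces fullness

For $v\in\mathbb R^D$, $D\ge2$, let $\pi_\tau(v)=\sum_{k=0}^{D-1}v_k\tau^k/k!$. Let $\Lambda_\delta=\delta\mathbb Z\cap[-1,1]$. For each $\tau\in\Lambda_\delta$, tile $\mathbb R^D$ by $\delta\times1\times\dots\times1$ boxes with short side parallel to $(\tau^k/k!)_{k<D}$.

**Restricted projection theorem** ([GGW, Theorem 2.1], case $m=1$). *Let $0<\beta<1$ and $\varepsilon>0$. Let $\mu$ be a measure on the unit ball with $\mu(B(v,\rho))\le A\rho^\beta$ for all $v,\rho$. If every point of $\operatorname{supp}\mu$ lies in at least $\delta^{\varepsilon-1}$ members of a family $\mathbb W$ of these boxes, then*
$$\#\mathbb W\ge c_{\varepsilon,D,\beta}\,\mu(\mathbb R^D)A^{-1}\delta^{-1-\beta+C_D\sqrt\varepsilon}.$$

**Lemma 4.** *Let $0<\beta<1$ and $\theta>0$. Let $\mu$ be a measure of mass at most $1$ on $B(0,1/2)$, with $\mu(B(v,\rho))\le A\rho^\beta$ for $\rho\ge\delta$. Call $v\in B(0,1/2)$ $\tau$-heavy if*
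$$\mu\{v':|\pi_\tau(v'-v)|\le\delta\}>A\delta^{\beta-\theta}.$$
*Then the average over $\tau\in\Lambda_\delta$ of the mass of the $\tau$-heavy points tends to $0$ with $\delta$, uniformly in $\mu$ and $A$.*

*Proof.* A $3\delta$-separated set of projections of $\tau$-heavy points has at most $A^{-1}\delta^{\theta-\beta}$ elements. So the $\delta$-neighbourhood of these points meets $O(A^{-1}\delta^{\theta-\beta})$ boxes of the $\tau$-tiling. Let $\mathbb W$ collect these boxes over all $\tau$.

Let $Y$ be the set of points that are heavy for at least $\delta^{\varepsilon-1}$ values of $\tau$. Convolve $\mu|_Y$ with the uniform probability on $B(0,\delta)$. The result satisfies the ball condition at all radii, with constant $2A$. The theorem gives $\mu(Y)\lesssim\delta^{\theta-C_D\sqrt\varepsilon}$. The average in question is at most $\mu(Y)+O(\delta^\varepsilon)$. Take $\varepsilon$ small. ∎

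The next result is the core of the paper.

**Theorem 5.** *Let $F$ be stationary, self-similar and ergodic under $S_{1/2}$. Assume that $f=\operatorname{Re}F$ is almost surely not identically zero. Let $w(z)=\sum w_kz^k$ be holomorphic near $0$, with every $w_{2k}$ real and nonzero. Suppose that for each small real $b$, the process*
$$G_b(x)=\operatorname{Re}\int_0^xw(bu)\,dF(u),\qquad1\le x\le2,$$
*has the same law as $f\circ\sigma_b$, for a deterministic $C^1$ map $\sigma_b$ with $1/2\le\sigma_b'\le2$. Then $f$ is full.*

*Proof.* We find $\kappa>0$ such that, for $-\kappa<a<1$,
$$\mathcal P(a)\ \Longrightarrow\ \mathcal P(a')\quad\text{for all }a'<\min(1,a+\kappa).\tag{3}$$
Iterating from $a=-\kappa/2$ then proves the theorem.

**Step 1: moments separate points.** Put $\varepsilon=(1-\alpha)/4$, choose $L=2^p$ with $L^\varepsilon\ge3$, and let $r_j=L^{-j}$.

Apply (1) to $T_xf$ for rational $x$. It shows that $f$ is almost surely constant on no interval. Choose a compact set $\mathcal C\subset\mathcal X$ of such functions with $\mathbb P(f\notin\mathcal C)<\varepsilon/(2p)$.

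A continuous $g$ whose moments $\int_0^sv^k\,dg$, $k\geq 0$, all vanish is constant between $0$ and $s$. By compactness there are therefore $K\ge1$ and $\eta>0$ such that
$$\max_{0\le k\le K}\Big|\int_0^sv^k\,dg(v)\Big|\ge\eta\qquad\Big(g\in\mathcal C,\ \frac1{2L}\le|s|\le1\Big).$$
Define
$$J(x)=\Big(\int_0^xu^{2k}\,df(u)\Big)_{0\le k\le K}\in\mathbb R^{K+1}.$$
For $x\in[1,2]$ and $y=x+rs$,
$$\int_x^y(u^2-x^2)^k\,df(u)=(2xr)^kr^\alpha\int_0^s\Big(v+\frac{rv^2}{2x}\Big)^k df_{x,r}(v).$$
The left side is a linear combination, with bounded coefficients, of the coordinates of $J(y)-J(x)$. If $f_{x,r}\in\mathcal C$ and $|s|\le1$, the last integral differs from $\int_0^sv^kdf_{x,r}$ by $O(r)$. Hence there are $j_0$ and $c>0$ such that
$$|J(y)-J(x)|\ge c\,r_j^{K+\alpha}\quad\text{if }j\ge j_0,\ f_{x,r_j}\in\mathcal C,\ \tfrac12r_{j+1}\le|y-x|\le r_j.\tag{4}$$

**Step 2: the moment vector gains dimension.** Set
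$$\delta_n=r_n^{K+1},\qquad\kappa=\frac{1-\alpha}{2K+2},$$
and assume $\mathcal P(a)$. Let $E_n$ be the random set of $x\in[1,2]$ such that:

- all but $\varepsilon n$ of the $j<n$ satisfy $j\ge j_0$ and $f_{x,r_j}\in\mathcal C$;
- $\ell(f_{x,r_n},2\delta_nr_n^{-\alpha})\le(\delta_nr_n^{-\alpha})^a$.

Each $f_{x,r_j}$ has the law of $f$. The ergodic theorem for $S_{1/2}$ and $\mathcal P(a)$ give $\mathbb E|E_n|\to1$.

Let $\mathcal B$ be a ball of radius $\delta_n$. For large $n$ we have $2\delta_n<cr_j^{K+\alpha}$ for all $j<n$. By (4), Lemma 1 applies to $E_n\cap J^{-1}\mathcal B$ between levels $0$ and $n$, with jumps of length one, $B=1$ and $Q=\varepsilon n$. So this set is covered by $3^nL^{\varepsilon n}\le r_n^{-2\varepsilon}$ intervals of length $r_n$.

The first coordinate of $J$ is $f$. By the second condition on $E_n$, the set has measure at most $r_n(\delta_nr_n^{-\alpha})^a$ in each of these intervals. Thus
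$$|E_n\cap J^{-1}\mathcal B|\le r_n^{1-a\alpha-2\varepsilon}\delta_n^a\le\delta_n^{a+\kappa}.\tag{5}$$

**Step 3: projection returns the gain.** Fix $0<\beta<\min(1,a+\kappa)$ and an integer $D>2K$. Put
$$\lambda=\delta_n,\qquad\delta=\lambda^D,\qquad E=E_n\cap E_{2n}\cap\dots\cap E_{Dn}.$$
Then $\mathbb E|E|\to1$. Since $\delta_{in}=\lambda^i$, (5) gives $|E\cap J^{-1}\mathcal B|\le(\rho/\lambda)^\beta$ for every ball $\mathcal B$ of radius $\rho\ge\delta$.

Work on the event $\sup_{[0,2]}|F|\le M$. Let $m_k(x)=\operatorname{Re}\big(w_k\int_0^xu^k\,dF\big)$. Taylor's formula gives
$$G_{\lambda\tau}(x)=\sum_{k<D}\lambda^km_k(x)\tau^k+O_{M,D}(\delta)\qquad(|\tau|\le1).$$
Put $V(x)=c_1\,(k!\lambda^km_k(x))_{k<D}$. For a small constant $c_1=c_1(M,D)>0$, we have $|V|<1/2$ and
$$|G_{\lambda\tau}(x)-G_{\lambda\tau}(y)|\le\delta\ \Longrightarrow\ |\pi_\tau(V(x)-V(y))|\le\delta.$$
The functions $m_0,m_2,\dots,m_{2K}$ are nonzero multiples of the coordinates of $J$. Hence $|J(x)-J(y)|\le C\lambda^{-2K}|V(x)-V(y)|$. So the image under $V$ of Lebesgue measure on $E$ satisfies the hypothesis of Lemma 4 with $A=C\lambda^{-2K-1}$. The exponent in $A$ does not depend on $D$.

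Apply Lemma 4 with $\theta=1/D$. Apart from a set of $(x,\tau)\in E\times\Lambda_\delta$ of normalised measure $o(1)$,
$$|\{y\in E:|G_{\lambda\tau}(y)-G_{\lambda\tau}(x)|\le\delta\}|\le C\delta^\beta\lambda^{-2K-2}.$$

We next remove the restriction $y\in E$. Let $\nu$ and $\nu'$ be the images under $G_{\lambda\tau}$ of Lebesgue measure on $[1,2]$ and on $E$. Consider the set of $z$ with $\nu[z-\delta,z+\delta]>2\nu'[z-\delta,z+\delta]$. It is covered by such intervals with overlap at most two, so its $\nu$-measure is at most $4(1-|E|)$.

Since $M$ is arbitrary, we conclude the following. If $x\in[1,2]$ and $\tau\in\Lambda_\delta$ are uniform and independent of each other and of $F$, then with probability tending to $1$,
$$|\{y\in[1,2]:|G_{\lambda\tau}(y)-G_{\lambda\tau}(x)|\le\delta\}|\le\delta^\beta\lambda^{-2K-3}.\tag{6}$$
By hypothesis we may replace $G_{\lambda\tau}$ by $f\circ\sigma_{\lambda\tau}$ here. For $x\in[5/4,7/4]$, the left side is then at least $\frac1{16}\ell(f_{\sigma_{\lambda\tau}(x),1/8},\delta)$. For fixed $(x,\tau)$, this has the law of $\frac1{16}\ell(f,\delta)$. Therefore
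$$\mathbb P\big(\ell(f,\delta)>16\,\delta^{\beta-(2K+3)/D}\big)\to0$$
along a geometric sequence of $\delta$. Since $\ell$ is monotone in $\delta$, and $D$ and $\beta$ are arbitrary, (3) follows. ∎

**Corollary 6.** *Let $F$ be stationary and self-similar, with law invariant under every $M_b$. If $\operatorname{Re}F\not\equiv0$ almost surely, then $\operatorname{Re}F$ is full.*

*Proof.* We have $S_rM_b=M_{rb}S_r$ and $S_rT_y=T_{y/r}S_r$. If $\Psi\in L^2$ is $S_{1/2}$-invariant, then
$$\|\Psi\circ M_b-\Psi\|_2=\|\Psi\circ M_{2^{-j}b}-\Psi\|_2\to0,$$
and likewise for $T_y$. This is Mautner's argument. It shows that almost every ergodic component is invariant under $M_b$ and $T_y$ for rational $b,y$, and hence for all $b,y$ by continuity. Apply Theorem 5 to each component with $w(z)=e(z)$ and $\sigma_b(x)=x$. Then integrate, using dominated convergence. ∎

## 4. Theta series: Theorem B and Corollary C

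Let $k=1/2$ for even $\gamma$ and $k=3/2$ for odd $\gamma$, and put $\alpha=1-k/2$. We show that $R_\gamma$ is of type $\alpha$. Theorem B then follows from Lemma 3.

The theta series
$$\phi(z)=\sum_{n\in\mathbb Z}\gamma(n)n^{k-1/2}e(n^2z)$$
is a nonzero modular form of weight $k$ on a congruence subgroup, cuspidal when $k=3/2$ [Shi, §2]. Let $G$ be the metaplectic double cover of $SL_2(\mathbb R)$, and put $\phi_g(z)=(cz+d)^{-k}\phi(gz)$. Then $\phi_g$ depends only on $\Gamma g$, for some lattice $\Gamma\subset G$.

For $g$ in a compact set and bounded $z=x+iy$,
$$|\phi_g(z)|\le Cy^{-3/4}.$$
For $k=3/2$, this holds because $y^{3/4}|\phi|$ is bounded. For $k=1/2$, we have $y^{1/4}|\phi(z)|\lesssim y^{1/4}+y^{-1/4}\lesssim e^{d(z,i)/4}$, where $d$ is hyperbolic distance. This gives the stronger bound $|\phi_g|\lesssim y^{-1/2}$.

The primitive of $\phi_g$ thus extends continuously to the real line and is locally Hölder of order $1/4$ there. So $F_g(s)=\int_0^s\phi_g(z)\,dz$ defines a continuous map $\Gamma\backslash G\to\mathcal X$. At the identity,
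$$F_1(s)=\frac{R_\gamma(s)-R_\gamma(0)}{\pi i}+\gamma(0)s.$$
For odd $\gamma$ the series $R_\gamma$ converges uniformly, by partial summation and the standard bound $\sum_{m\le X}a_me(mt)=O(X^{k/2}\log X)$ for cusp form coefficients.

Condition (ii) follows from the Hölder bound when $k=3/2$. When $k=1/2$ it follows from (2), because $R_\gamma\in H^s$ for all $s<3/4$.

Let $n(y)$, $a(r)$ and $\bar n(b)$ be the one-parameter subgroups acting by $z+y$, $rz$ and $z/(1+bz)$. Changing variables gives
$$F_{gn(y)}=T_yF_g,\qquad F_{ga(r)}=S_rF_g,$$
$$F_{g\bar n(b)}\Big(\frac x{1-bx}\Big)=\int_0^x(1-bu)^{k-2}\,dF_g(u)\qquad(|bx|<1).$$

Choose $\Gamma g$ according to Haar probability and write $F=F_g$. Then $F$ is stationary and self-similar, and it is ergodic by Moore's theorem.

Fix $c\ne0$. If $\operatorname{Re}(cF_g)\equiv0$, then $F_g$ is real analytic by Schwarz reflection, so $S_rF_g\to0$ as $r\to0$. But $F_g\not\equiv0$, since $\phi\ne0$. By (1), this event has probability zero.

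All Taylor coefficients of $w(z)=(1-z)^{k-2}$ are positive. Theorem 5, applied to $cF$ with $\sigma_b(x)=x/(1-bx)$, shows that $\operatorname{Re}(cF)$ is full.

It remains to identify the tangents, which we do by Hopf's argument. The points of $\Gamma\backslash G$ whose forward $a(1/2)$-orbit equidistributes form a set of full measure. This set is invariant under every $a(r)$. It is invariant under every $\bar n(b)$, because $\bar n(b)a(r)=a(r)\bar n(rb)$. The products $n(x)a(r)\bar n(b)$ give local coordinates on $G$, so by Fubini the set contains $\Gamma n(x)$ for almost every $x$.

Since $(F_1)_{x,r}=F_{n(x)a(r)}$, the empirical measures of $F_1$ at such an $x$ converge to the law of $F$. Hence $R_\gamma$ is of type $\alpha$. This proves Theorem B. ∎

**Proof of Corollary C.** Assume $u_0$ is nonconstant. Then $c(n)=in\hat u_0(n)$ is a nonzero periodic sequence. Write $v=p/q$. Define $\gamma(qn-p)=c(n)e^{inx_0}$, and $\gamma(m)=0$ for other $m$. This sequence is periodic and nonzero. Completing the square,
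$$u(t,x_0+2vt)=\hat u_0(0)-iq\,e^{iv^2t}\sum_{m\ne-p}\frac{\gamma(m)}{m+p}\,e(m^2s),\qquad s=-\frac t{2\pi q^2}.$$
Put $\gamma_\pm(m)=\gamma(m)\pm\gamma(-m)$, and set $R_0=0$. Since $(m+p)^{-1}=m^{-1}-pm^{-2}+O(m^{-3})$, the sum equals $R_{\gamma_-}(s)-pR_{\gamma_+}(s)$ plus a function in $H^1$. By Lemma 3:

- if $\gamma$ is not even, the dimension is $7/4$;
- if $\gamma$ is even and $v\ne0$, the dimension is $5/4$.

If $\gamma$ is even and $v=0$, the sum vanishes and the restriction is constant. ∎

## 5. Spatial profiles

In this section $\alpha=1/2$, the period is $1$, and $N=2^j$. We write $\|\cdot\|$ for distance to $\mathbb Z$ and $\bar d$ for the upper density of a set of indices $j$.

Let $\mu$ be a complex measure on $\mathbb R/\mathbb Z$ with at least one atom. Put
$$z_n(x)=\hat\mu(n)e(n^2t+nx),\qquad U^\pm(x)=\sum_{\pm n\ge1}\frac{z_n(x)}{2\pi in}.$$
A superscript $\nu$ indicates that $\mu$ has been replaced by $\nu$.

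Define
$$\omega_d(N)=\inf_{h\in\mathbb Z\setminus\{0\}}\max\big(|h|/N,\ N\|2ht-d\|\big),$$
and consider the condition
$$\lim_{\eta\to0}\bar d\{j:\omega_d(2^j)<\eta\}=0.\tag{D$_d$}$$
Let $\Delta$ be the countable group generated by the locations of the atoms of $\mu$. Call $t$ *admissible* if (D$_d$) holds for every $d\in\Delta$, and for $d=y-y'$ for $|\mu|\otimes|\mu|$-almost every $(y,y')$.

**Theorem 7.** *If $t$ is admissible, then $U^++U^-$ and $U^+$ are of type $1/2$.*

### 5.1 Diophantine preliminaries

**Lemma 8.** *Almost every $t$ is admissible. If $\mu$ is supported on finitely many rationals, every badly approximable $t$ is admissible.*

*Proof.* If $\omega_d(N)<\eta$, then for all $N'\in[N,2N]$ the affine lattice
$$\mathcal L_{d,N'}=\{(N'(k+2ht-d),\,h/N'):k,h\in\mathbb Z\}$$
has a nonzero point in $[-2\eta,2\eta]^2$.

Let $d$ be irrational. For almost every $t$, these affine lattices equidistribute with respect to $\log N'$ in the space of unimodular affine lattices. This is the genericity theorem of Frączek, Shi and Ulcigrai [FSU, §2.1], applied to the constant function $\varphi=-d$. For $d=0$, equidistribution in the space of lattices follows from Hopf's argument, as in Section 4. In both spaces the event above has measure $O(\eta^2)$, so (D$_d$) holds for almost every $t$.

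If $qd\in\mathbb Z$, then $\omega_0\le q\,\omega_d$, so (D$_0$) implies (D$_d$). Fubini's theorem now gives the first claim. For the second, note that $\omega_0(N)^2\ge\inf_{h\ne0}|h|\,\|2ht\|>0$. ∎

Fix an admissible $t$ from now on. For $R\ge1$ put
$$\Sigma_d(N,R)=\sum_{h\ne0}\Big(1+\frac{R|h|}N\Big)^{-2}\big(1+N\|2ht-d\|\big)^{-2},\qquad\Sigma_*=\iint\Sigma_{y-y'}\,d|\mu|(y)\,d|\mu|(y').$$

**Lemma 9.** *Let $\Sigma$ be $\Sigma_*$ or $\Sigma_d$ with $d\in\Delta$. For each $\varepsilon>0$, $\bar d\{j:\Sigma(2^j,R)>\varepsilon\}\to0$ as $R\to\infty$.*

*Proof.* Let $\eta\le1$. If $\omega_0(N)\ge\eta$, then every $\mathcal L_{d,N}$ is $\eta$-separated, so $\Sigma_d\le C_\eta$ for all $d$.

Suppose also that $\omega_d(N/Q)\ge\eta$, where $Q$ is a power of two. Then each $h\ne0$ satisfies $|h|/N\ge\eta/Q$ or $N\|2ht-d\|\ge\eta Q$. Summing over the separated set gives $\Sigma_d(N,R)\le C_\eta/Q$ for $R\ge Q^2$. This proves the claim for $\Sigma_d$ whenever (D$_d$) holds.

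For $\Sigma_*$, restrict to the $j$ with $\omega_0(2^j)\ge\eta$, where the integrand is bounded. By the reverse Fatou lemma and dominated convergence, the upper Cesàro mean of $\Sigma_*$ over these $j$ tends to $0$ as $R\to\infty$. Let $\eta\to0$. ∎

### 5.2 Compactness

Call $j$, or $N=2^j$, *$\eta$-regular* if $\omega_0(2^i)\ge\eta\,2^{-|i-j|/2}$ for all $i\ge0$.

The irregular $j$ have upper density tending to $0$ with $\eta$. To see this, let $B=\{i:\omega_0(2^i)<\eta\}$ and assume $\bar d(B)<1/10$. Suppose $i$ witnesses the irregularity of $j$, and put $l=|i-j|$. Since $\omega_0(2N)\le2\omega_0(N)$, all integers in $[i,i+l/2]$ lie in $B$. For large $j$, the bound on $\bar d(B)$ forces $i\le2j$. Then $B\cap[0,3j]$ contains at least one sixth of the integers in $[j-3l/2,j+3l/2]$. The Hardy–Littlewood maximal inequality bounds the upper density of such $j$ by $C\bar d(B)$.

We use the estimate of Fiedler, Jurkat and Körner [FJK]. If $|t-p/q|\le q^{-2}$ and $(p,q)=1$, then a sum of $e(n^2t+nx)$ over at most $P$ consecutive integers is $O(Pq^{-1/2}+q^{1/2})$, uniformly in $x$.

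Let $P=2^i$ and $\omega=\omega_0(P)\in(0,1]$. Dirichlet's theorem gives such a fraction with $q\le4P/\omega$ and $P\|2qt\|\le\omega/2$. The definition of $\omega$ forces $q\ge\omega P$, so the sum is $O((P/\omega)^{1/2})$. Hence, for $\eta$-regular $N$, any measure $\nu$ and any block $I$ of at most $P$ consecutive integers,
$$\Big|\sum_{n\in I}z_n^\nu(x)\Big|\le C_\eta\|\nu\|_{TV}\,P^{1/2}\max(P/N,N/P)^{1/4}.\tag{7}$$

Given $\varepsilon>0$, choose $\eta$ small. Every large $i$ is then within $\varepsilon i$ of an $\eta$-regular $j$. By (7) and partial summation, the series $U^\pm$ converge uniformly and are Hölder of every order less than $1/2$. This is condition (ii).

Define $Z_{x,N}=(W,F^+,F^-)\in\mathcal X^3$ by
$$W(\xi)=N^{-1/2}\int_0^{N\xi}z_{\lceil v\rceil}(x)\,dv,\qquad F^\pm=(U^\pm)_{x,1/N}.$$
At $\eta$-regular scales, all three components are Hölder of order $1/4$ on every unit interval, with constant $C_\eta\|\mu\|_{TV}$. For $W$ this follows directly from (7). For $F^\pm$, partial summation on dyadic blocks bounds an increment over a length $s\le1$ by a constant times
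$$\sum_{\rho\in2^{\mathbb Z}}\min(1,\rho s)\,\rho^{-1/2}\max(\rho,1/\rho)^{1/4}\lesssim s^{1/4}.$$

So at $\eta$-regular scales, $Z_{x,N}$ lies in a compact set $\mathcal K_\eta$ independent of $x$. The measures $\frac1n\sum_{j<n}\delta_{Z_{x,2^j}}$ are therefore tight. We call their limit points the *tangent triples* at $x$. Every tangent of $U^+$ or $U^++U^-$ comes from a tangent triple.

Introduce the continuous maps
$$\mathsf SZ=(S_2W,\ S_{1/2}F^+,\ S_{1/2}F^-),\qquad\mathsf T_yZ=(M_yW,\ T_yF^+,\ T_yF^-),$$
$$\mathsf M_bZ=\big(T_bW,\ M_{-b}(F^+-A_b),\ M_{-b}(F^-+A_b)\big),\qquad A_b(s)=\int_0^s\!\!\int_0^be(\xi u)\,dW(\xi)\,du.$$
Then $Z_{x,2N}=\mathsf SZ_{x,N}$, so tangent triples are $\mathsf S$-invariant.

Let $d\mu_m(y)=e(my)\,d\mu(y)$ and $\zeta_m(x)=e(-m^2t-mx)$. We have the Galilean identity
$$z_n(x+2mt)=\zeta_m(x)\,z^{\mu_m}_{n+m}(x),$$
and also $dF^\pm=N^{-1/2}\sum_{\pm n\ge1}z_n(x)e(ns/N)\,ds$. These give
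$$Z_{x+y/N,N}=\mathsf T_yZ_{x,N}+o(1),\qquad Z_{x+2mt,N}=\zeta_m(x)\,\mathsf M_{m/N}Z^{\mu_m}_{x,N}+o(1).\tag{8}$$
The errors come from replacing sums by integrals and from the term $n=0$. They are locally $O(N^{-1/2})$, uniformly in $x$, for bounded $y$ and bounded $m/N>0$.

### 5.3 Two averaging tools

**Lemma 10.** *Let $\psi_j$ be uniformly bounded measurable functions on $[0,1)$. Suppose that for each $\varepsilon>0$ there is $p$ such that, outside a set of $j$ of upper density at most $\varepsilon$:*

- *$\psi_j$ oscillates by at most $\varepsilon$ on each dyadic interval of length $2^{-j-p}$;*
- *its mean on each dyadic interval of length $2^{-j+p}$ has modulus at most $\varepsilon$.*

*Then $\frac1n\sum_{j<n}\psi_j\to0$ almost everywhere.*

*Proof.* Let $\mathbb E_i$ be conditional expectation on the dyadic intervals of length $2^{-i}$. For nonexceptional $j\ge p$, $\psi_j$ is within $2\varepsilon$ of $\mathbb E_{j+p}\psi_j-\mathbb E_{j-p}\psi_j$. Along each residue class modulo $2p$, these are bounded martingale differences. Their averages tend to zero almost everywhere. ∎

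Fix a smooth $\chi\ge0$ of integral $1$, supported in $[-2,2]$ and positive on $[-1,1]$. Let $\varphi$ be a Schwartz function, let $\nu$ be the atomic or the continuous part of $\mu$, and put
$$V(x)=N^{-1/2}\sum_n\varphi(n/N)z^\nu_n(x).$$
Uniformly in $x$, as $N\to\infty$,
$$\int|V(x+Ry/N)|^2\chi(y)\,dy=\|\varphi\|_2^2\sum_y|\nu\{y\}|^2+o(1)+O(\Sigma_*(N,R)).\tag{9}$$
Indeed, the left side equals
$$\sum_h\hat\chi\Big(\!-\frac{Rh}N\Big)\iint e\big(h(x-y)+h^2t\big)\,\frac1N\sum_n\varphi\Big(\frac{n+h}N\Big)\overline{\varphi\Big(\frac nN\Big)}e\big(n(2ht-y+y')\big)\,d\nu(y)\,d\bar\nu(y').$$
By Poisson summation, the normalised inner sum is $O((1+N\|2ht-y+y'\|)^{-2})$, uniformly in $h$. This bounds the terms $h\ne0$. The term $h=0$ tends to the main term by dominated convergence.

### 5.4 Reduction to atoms, and nondegeneracy

Let $\nu$ be the continuous part of $\mu$, and let $\varphi\in C_c^\infty$. By (7), $V$ is $O_\eta(N)$-Lipschitz at regular scales. By (9) and Lemma 9, Lemma 10 applies to $\psi_j=\min(1,|V|^2)$. So for almost every $x$, $V(x)\to0$ along a set of $j$ of density one.

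At regular scales, the value of any component of $Z^\nu_{x,N}$ at a fixed rational point is uniformly approximated by such a $V$. For $F^\pm$, smoothly remove the frequencies $|n|\le\varepsilon N$ and $|n|\ge N/\varepsilon$. For $W$, smooth the ends of the range of summation over $\varepsilon N$ terms. By (7), the errors are $O_\eta(\varepsilon^{1/4})+o(1)$.

Only countably many $\varphi$ are needed. Together with equicontinuity, this shows that $Z^\nu_{x,2^j}\to0$ in density for almost every $x$. The continuous part therefore does not affect tangent triples, and **we assume from now on that $\mu$ is purely atomic.**

Now apply (9) with $\nu=\mu$, whose main term is positive. Fix a nonzero $\psi\in C_c^\infty(0,1)$, and write $F=F^++F^-$. For the choices $\varphi=\psi$ and $\varphi(\xi)=\int\psi(s)e(\xi s)\,ds$, the value $V(x+y/N)$ equals, up to $o(1)$,
$$\int\psi(\xi)e(y\xi)\,dW(\xi)\qquad\text{and}\qquad\int\psi(s-y)\,dF(s),$$
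respectively.

Given $\varepsilon>0$, Lemma 9 and (9) therefore provide $R$ and $c>0$ with the following property. Outside a set of $j$ of upper density $\varepsilon$, both $|W|$ and $|F|$ have supremum at least $c$ on $[-2R-1,2R+1]$. This is a closed condition. Hence every tangent triple satisfies
$$W\not\equiv0\quad\text{and}\quad F\not\equiv0\quad\text{almost surely}.\tag{10}$$

### 5.5 Symmetries of tangent triples

**Lemma 11.** *Let $\mathcal J\subset(0,\infty)$ be an open interval and $\varepsilon,\varepsilon'>0$. For all large $R$, outside a set of $j$ of upper density at most $\varepsilon$, there is an integer $m$ with*
$$m/N\in\mathcal J,\qquad\|\mu_m-\mu\|_{TV}<\varepsilon',\qquad\|2mt\|\le2R/N.$$

*Proof.* Let $y_l$ be the locations of the atoms. The middle condition defines a neighbourhood of zero in the compact group $\overline{\{(my_l)_l:m\in\mathbb Z\}}$. By Stone–Weierstrass, there is a real-valued finite sum $P(m)=\sum_{d\in\Delta}p_d\,e(-md)$ such that $p_0>0$, and $P(m)\le0$ whenever that condition fails.

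Take $0\le\varphi\in C_c^\infty(\mathcal J)$ of integral $1$. Poisson summation in $k$ gives
$$\frac1R\sum_{m,k}\varphi\Big(\frac mN\Big)P(m)\chi\Big(\frac{N(2mt-k)}R\Big)=\sum_{d,h}p_d\,\hat\chi\Big(\frac{Rh}N\Big)\frac1N\sum_m\varphi\Big(\frac mN\Big)e\big(m(2ht-d)\big).$$
The terms with $h=0$ tend to $p_0$. The others contribute $O(\sum_d|p_d|\Sigma_d(N,R))$. By Lemma 9, the sum is positive outside a set of $j$ of small upper density. A positive term on the left supplies $m$. ∎

**Proposition 12.** *For almost every $x$, every tangent triple at $x$ is invariant under all $\mathsf T_y$, all $\mathsf M_b$ with $b\ge0$, and multiplication by unimodular constants.*

*Proof.* Fix a continuous $\Psi:\mathcal X^3\to[-1,1]$. Let $\Psi'$ be either $\Psi\circ\mathsf T_y$ or
$$\Psi'(Z)=\int_0^1\Psi(e(\theta)\mathsf M_bZ)\,d\theta.$$
We verify the hypotheses of Lemma 10 for $\psi_j(x)=(\Psi-\Psi')(Z_{x,2^j})$. Fix $\varepsilon$, and restrict to large $\eta$-regular scales, with $\eta$ so small that the other scales have upper density at most $\varepsilon$.

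The oscillation condition follows from (8) and the compactness of $\mathcal K_\eta$. For $\Psi'=\Psi\circ\mathsf T_y$, the mean condition also follows from (8). Indeed, a translation by $y/N$ changes a mean over an interval of length $2^p/N$ by $O(|y|2^{-p})$.

Consider the second choice of $\Psi'$. The functions $\theta\mapsto\Psi(e(\theta)\mathsf M_bZ)$, $Z\in\mathcal K_\eta$, are equicontinuous. So they are within $\varepsilon$ of their Fejér means of some fixed order $k_0$. Choose $q$ with $k_0q^{-1/2}<\varepsilon$.

The Hölder bound of §5.2 applies to the measure $\mu_m-\mu$. Together with (8), it gives $\varepsilon'>0$ such that
$$|\Psi(Z_{x+2mt,N})-\Psi(\zeta_m(x)\mathsf M_bZ_{x,N})|<\varepsilon$$
whenever $m/N\in(b,b+\varepsilon')$ and $\|\mu_m-\mu\|_{TV}<\varepsilon'$.

Apply Lemma 11 to $q$ mutually separated subintervals of $(b,b+\varepsilon')$. After discarding a further set of $j$ of upper density $\varepsilon$, we obtain such integers $m_1,\dots,m_q$ with $\|2m_it\|\le2R/N$ and $|m_i-m_{i'}|\ge cN$ for $i\ne i'$. Here $R$ and $c>0$ are fixed.

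Let $I$ have length $2^p/N$. The mean over $I$ of $\Psi(Z_{x,N})$ differs by $O(R2^{-p})$ from that of $q^{-1}\sum_i\Psi(Z_{x+2m_it,N})$. Pointwise, the latter function differs from $\Psi'(Z_{x,N})$ by at most
$$2\varepsilon+\sum_{0<|k|\le k_0}\Big|\frac1q\sum_i\zeta_{m_i}(x)^k\Big|.$$
Each term of this sum has mean square at most $1/q+O(c^{-1}2^{-p})$ on $I$, because the frequencies $km_i$ are $cN$-separated. For large $p$, the mean of $\psi_j$ on $I$ is therefore $O(\varepsilon)$.

By Lemma 10, for almost every $x$, the functions $\Psi$ and $\Psi'$ have equal integrals under every tangent triple. Use a countable determining family of $\Psi$ and rational $y,b$. The case $b=0$ gives invariance under unimodular constants. The other cases then give invariance under $\mathsf M_b$ and $\mathsf T_y$. Continuity extends this to real parameters. ∎

### 5.6 Proof of Theorem 7

Let $(W,F^+,F^-)$ be a tangent triple as in Proposition 12. Both $W$ and $F=F^++F^-$ are stationary, self-similar and invariant under all $M_b$. Note that $\mathsf T$ and $\mathsf M$ exchange roles between the two.

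By (10) and invariance under unimodular constants, their real parts are almost surely not identically zero. By Corollary 6, $\operatorname{Re}W$ and $\operatorname{Re}F$ are full. The same invariance shows that $\operatorname{Re}(cF)$ is full for all $c\neq0$. This proves the theorem for $U^++U^-$.

For $U^+$ it suffices, for the same reason, to show that $f=\operatorname{Re}F^+$ is full. We prove that for $a<1$,
$$\mathcal P(a)\ \Longrightarrow\ \mathcal P(a')\quad\text{for all }a'<(1+a)/2.\tag{11}$$
Iterating from $a=-1$ then finishes the proof.

The function $f_b=\operatorname{Re}M_{-b}(F^+-A_b)$ has the law of $f$. Let $M=\sup_{[-1,1]}(|W|+|F^+|)$. Integration by parts gives
$$f_b(s)=f(s)-s\operatorname{Re}W(b)+O(Mb)\qquad(|s|\le1,\ 0\le b\le1).\tag{12}$$
So the symmetry adds a slope, and we already know that the slopes are well spread.

Fix an integer $D\ge2$. Put $\lambda=2^{-n}$, $\rho=\lambda^D$ and $v=S_{\rho^2}\operatorname{Re}W$. Then $v$ has the law of $\operatorname{Re}W$, so it is stationary and full. Hence the set
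$$E=\{\tau\in[0,1]:\ell(T_\tau v,\lambda^k)\le\lambda^{k-1}\text{ for }1\le k\le D\}$$
satisfies $\mathbb E|E|\to1$. Assume $\mathcal P(a)$ for $f$. With probability tending to $1$,
$$M+\sup_{[0,1]}|v|\le\lambda^{-1/2},\qquad\ell(S_{\lambda^i}f,\lambda^{D-1})\le\lambda^{(D-1)a}\quad(0\le i\le D).$$
Work on this event, with $n$ large. Suppose that $\tau\in E$, $|s|\le1$ and $|f_{\rho^2\tau}(s)|\le\rho^2$. By (12),
$$|f(s)-\rho\,v(\tau)s|\le\rho^2/(2\lambda).\tag{13}$$

Split the range of $s$ into the shells $\lambda^{i+1}<|s|\le\lambda^i$ for $0\le i<D$, and the interval $|s|\le\lambda^D$, which we index by $i=D$. In piece $i$ we have two bounds.

- By (13), $|f(s)|\le\rho\lambda^{i-1}$. This confines $s$ to a set, independent of $\tau$, of measure at most $\lambda^i\ell(S_{\lambda^i}f,\lambda^{D-1})\le\lambda^{i+(D-1)a}$.
- For fixed $s$ and $i<D$, (13) confines $v(\tau)$ to an interval of length $\lambda^{D-i-2}$. So the possible $\tau\in E$ have measure at most $\lambda^{D-i-3}$. For $i\ge D-3$, including $i=D$, this last bound is trivial.

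By Fubini,
$$\int_E\ell(f_{\rho^2\tau},\rho^2)\,d\tau\le(D+1)\lambda^{D(1+a)-4}.$$
Each $f_{\rho^2\tau}$ has the law of $f$. Markov's inequality in $\tau$ therefore gives
$$\mathbb P\big(\ell(f,\lambda^{2D})>\lambda^{D(1+a)-5}\big)\to0.$$
Since $D$ is arbitrary, (11) follows. ∎

## 6. Proof of Theorem A

Return to period $2\pi$. Let $v_0\in BV$ have a jump, and let $\mu$ be the derivative of $v_0(2\pi\,\cdot)$. By Lemma 8 and Theorem 7, for almost every $t$ the functions
$$\sum_{n\ne0}\hat v_0(n)e^{inx\pm in^2t},\qquad\sum_{n\ge1}\hat v_0(n)e^{inx\pm in^2t}\tag{14}$$
are of type $1/2$ in the variable $x/2\pi$.

Suppose instead that $v_0$ is piecewise Lipschitz with its jumps in $2\pi\mathbb Q$, and that $t/2\pi$ is badly approximable. Apply the same results to the atomic part of $\mu$. The remainder contributes a function in $H^1$, which Lemma 3 absorbs.

In each case it now suffices to write the solution in the form required by Lemma 3.

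**Schrödinger.** The linear solution is a constant plus the first sum in (14), with $v_0=u_0$. For the cubic equation with data in $H^s$, $s>0$, the smoothing theorem of Erdoğan and Tzirakis [ET] states that
$$u(t)-e^{ict}e^{it\partial_x^2}u_0\in H^{s+a}\qquad\text{for }a<\min(2s,1/2),$$
where $c$ is a real constant. Since $BV\subset H^s$ for all $s<1/2$, the difference lies in $H^{3/4}$. Lemma 3 applies.

**Linearised BO, ILW and Smith.** Each $\Omega$ is odd and satisfies $\Omega(n)=n^2+c_1n+c_0+O(n^{-2})$ as $n\to+\infty$. Hence
$$u(t,x)=\operatorname{Re}\Big(2e^{-ic_0t}\sum_{n\ge1}\hat u_0(n)e^{in(x-c_1t)-in^2t}+g(x)\Big),\qquad g\in H^1.$$
Lemma 3 applies.

**Nonlinear BO.** The symmetry $u\mapsto a+u(t,x-2at)$ lets us assume that $u_0$ has mean zero. Put $v_0=-iu_0e^{-i\partial_x^{-1}u_0}$. This function is in $BV$, has the same jump locations as $u_0$, and is piecewise Lipschitz if $u_0$ is.

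For data in $H^s$ with $0\le s<1/2$, Gérard, Kappeler and Topalov [GKT, Theorem 1] prove that
$$u(t)=2\operatorname{Re}\Big(ie^{i\partial_x^{-1}u(t)}e^{-ict}\sum_{n\ge1}\hat v_0(n)e^{inx+in^2t}\Big)+r(t),\qquad r(t)\in H^{3s},$$
where $c$ is the mean of $u_0^2$. Take $s=1/3$. At the times under consideration the sum is continuous, so $u(t)$ is bounded. Therefore $e^{i\partial_x^{-1}u(t)}$ is Lipschitz and nowhere zero, and Lemma 3 applies. ∎
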